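\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IE}{\mathbb E}
\newcommand{\calp}{\mathcal P}
\newcommand{\cale}{\mathcal E}
\newcommand{\calg}{\mathcal G}
\newcommand{\calj}{\mathcal J}
\newcommand{\cals}{\mathcal S}
\newcommand{\FIN}{\mathcal{FIN}}
\newcommand{\rt}{\rho^{(2)}}
\newcommand{\sumG}{\sideset{}{^G}\sum}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{A uniform gap for the $L^2$-torsion of automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

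\begin{document}

\begin{abstract}
We give a formula for the $L^2$-torsion of an automorphism of a relatively hyperbolic
group which preserves the peripheral structure. The group may have any number of ends,
and the peripheral subgroups need only have finite classifying spaces for proper actions.
After the peripheral terms are subtracted, the torsion is zero if the automorphism grows
polynomially in the relative metric, and at most $-c/m$ otherwise. Here $m$ is the largest
order of a finite subgroup and $c>0$ is an absolute constant. In particular, the
$L^2$-torsion of exponentially growing free-by-cyclic groups is bounded away from zero
independently of the rank.
\end{abstract}

\maketitle

\section{Introduction}

The $L^2$-torsion of the mapping torus of a surface homeomorphism is $-1/6\pi$ times the
volume of its hyperbolic pieces, by L\"uck--Schick~\cite{LS}. It therefore vanishes exactly
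when there is no pseudo-Anosov piece. Otherwise the theorem of Kazhdan--Margulis~\cite{KM}
bounds it away from zero, independently of the surface. This paper extends both facts to
automorphisms of hyperbolic and relatively hyperbolic groups.

A group $G$ is \emph{$\FIN$-finite} if it has a finite model for $\underline EG$.
Hughes and L\"uck~\cite{HL} define the $L^2$-torsion $\rt(\Phi)$ of an automorphism of
such a group, subject to a condition called $\det$-finiteness. When $G$ is hyperbolic and
one-ended relative to virtually polycyclic groups, they express $\rt(\Phi)$ as a sum over
the flexible vertices of the JSJ decomposition, that is, in terms of $3$-manifolds.

Without one-endedness there are further terms, which need not come from $3$-manifolds.
For free groups, L\"uck~\cite[Theorem~7.29]{Lu} showed that $\rt(\Phi)\le0$.
Clay~\cite{Cl17} wrote $\rt(\Phi)$ as a sum over the exponentially growing strata of a
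relative train track map and bounded its absolute value from above. He conjectured that
it is non-zero whenever $\Phi$ grows exponentially, and proved this under a chain flare
condition~\cite{Cl21}. Robinson Arrieta~\cite{RA} has since shown that this condition
fails on the rose for atoroidal irreducible automorphisms.

To state our results, let $G$ be hyperbolic relative to a finite, possibly empty,
collection $\calp$ of infinite $\FIN$-finite groups. Let $\Phi\in\Aut(G)$ permute their
conjugacy classes, and let $m(G)$ be the largest order of a finite subgroup of $G$.
The \emph{factors} of $G$ are the infinite vertex groups of a Stallings--Dunwoody
decomposition relative to $\calp$. The \emph{flexible subgroups} are the non-elementary
flexible vertex groups of the canonical JSJ trees of the factors. For a peripheral or
flexible subgroup $P$ we write $\Phi_P$ for the first return automorphism. Finally, choose
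a relative train track map for $\Phi$ on a Stallings--Dunwoody tree relative to $\calp$.
Each stratum $\cale$ gives a diagonal block $u$ of the induced map on $1$-chains. We write
$D(\cale)$ for the logarithm of the Fuglede--Kadison determinant of the associated operator
$1-\widetilde u$ over $G\rtimes_\Phi\IZ$, see Section~\ref{sec:basics}.

\begin{theorem}[Decomposition formula]\label{the:formula}
In this situation $\Phi$ is $\det$-finite, and
\[
\rt(\Phi)=\sum_P\rt(\Phi_P)+\sum_Q\rt(\Phi_Q)-\sum_{\cale}D(\cale).
\]
Here $P$ and $Q$ run through the $\Phi$-orbits of conjugacy classes of peripheral and of
flexible subgroups, and $\cale$ runs through the exponentially growing strata.
\end{theorem}

Under the hypotheses of Hughes and L\"uck only the middle sum survives, and we recover
their theorem. Our main result says that the last two sums cannot be small unless they
vanish. Let $|g|$ be the word length with respect to the union of a finite generating set
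and the groups in $\calp$.

\begin{theorem}[Uniform gap]\label{the:gap}
There is an absolute constant $c>0$ such that, for all $G$, $\calp$ and $\Phi$ as above,
exactly one of the following holds.
\begin{enumerate}[(i)]
\item For every $g\in G$ the sequence $|\Phi^n(g)|$ is bounded by a polynomial, and
$\rt(\Phi)=\sum_P\rt(\Phi_P)$.
\item For some $g\in G$ the sequence $|\Phi^n(g)|$ grows exponentially, and
\[
\rt(\Phi)\le\sum_P\rt(\Phi_P)-\frac{c}{m(G)}.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:gap}
Let $G$ be hyperbolic relative to finitely many virtually polycyclic groups. Every
$\Phi\in\Aut(G)$ satisfies $\rt(\Phi)=0$ or $\rt(\Phi)\le-c/m(G)$. If $G$ is hyperbolic,
the first case occurs exactly when $\Phi$ grows polynomially. In particular,
\[
\rt(F_N\rtimes_\Phi\IZ)\le-c
\]
for every $N$ and every exponentially growing $\Phi\in\Aut(F_N)$.
\end{corollary}

The last statement is a uniform version of Clay's conjecture. The constant depends neither
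on the rank nor on the stretch factor, which can be arbitrarily close to $1$. The
dependence on $m(G)$ is optimal, since replacing $\Phi$ by $\Phi\times\id_K$ for a finite
group $K$ divides the torsion by $|K|$. We use neither residual finiteness nor the
Determinant Conjecture. We do not determine the best value of $c$. The Gieseking manifold
shows that it is at most $0.0538\ldots$.

The main step is the lower bound for $D(\cale)$ in Theorem~\ref{the:track}.
Section~\ref{sec:trees} spreads a determinant over the paths of a tree, as weights which
pay for cutting a long path at an edge. Section~\ref{sec:path} shows that the average cost
of a random cut is bounded below in terms of its entropy. Section~\ref{sec:thick}
constructs a random cut which uses each weight at most an absolute constant times its
entropy. The entropy then cancels, and this is the source of the uniformity. Earlier ideas
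on which these steps rest are credited in the respective sections.

\section{Basics about $L^2$-torsion of endomorphisms}\label{sec:basics}

Let $G$ be a countable group, $\Phi\in\Aut(G)$ and $\Gamma=G\rtimes_\Phi\langle t\rangle$.
We use the standard properties of the Fuglede--Kadison determinant
\cite[Theorem~3.14]{Lu} without comment.

Let $u$ be a $\Phi$-linear endomorphism of a finitely generated projective $\IQ G$-module
$N$, so that $u(gx)=\Phi(g)u(x)$. It extends to a bounded operator on
$\ell^2N=\ell^2G\otimes_{\IQ G}N$. On $\ell^2\Gamma\otimes_{\IQ G}N$ put
$\widetilde u(\gamma\otimes x)=\gamma t^{-1}\otimes u(x)$. Define
\[
D(u)=\ln{\det}_\Gamma(1-\widetilde u),\qquad q_n=\sum_{k=0}^nu^k(u^k)^* .
\]
The operator $q_n$ on $\ell^2N$ is $G$-equivariant and satisfies $q_n\ge1$.

\begin{lemma}\label{lem:szego}
The operator $1-\widetilde u$ is a weak isomorphism of determinant class, and
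\[
D(u)\ge\limsup_{n\to\infty}\frac{\ln\det_G q_n}{2n}\ge0 .
\]
\end{lemma}

\begin{proof}
The space $\ell^2\Gamma\otimes N$ is a sum of copies of $\ell^2N$ indexed by $\IZ$, and
$\widetilde u$ maps each copy to the next by $u$. Let $\Delta_n$ be the compression of
$\Delta=(1-\widetilde u)^*(1-\widetilde u)$ to the copies $0,\dots,n-1$. Then
$\Delta_n=U^*U+B^*B$, where $U$ is the compression of $1-\widetilde u$, which is unipotent,
and $B$ is the component of $\widetilde u$ landing in the $n$th copy. Since
$BU^{-1}=(u^n,\dots,u)$, we get
\[
{\det}_G\Delta_n={\det}_G\bigl(1+BU^{-1}(BU^{-1})^*\bigr)={\det}_Gq_n .
\]
As $\Delta$ is tridiagonal, $\frac1n\tr_Gp(\Delta_n)\to\tr_\Gamma p(\Delta)$ for every
polynomial $p$, and hence for every continuous function. Thus
$\tr_\Gamma\ln(\Delta+\varepsilon)\ge\limsup\frac1n\ln\det_Gq_n\ge0$ for all
$\varepsilon>0$. Let $\varepsilon\to0$.
\end{proof}

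Now let $N$ be a $\IQ G$-module of type FP with a $\Phi$-linear endomorphism $u$. Lift $u$
to an endomorphism $u_*$ of a finite projective resolution and put
$\rho(N,u)=\sum_i(-1)^iD(u_i)$. If $N$ is a $\IQ\Gamma$-module we write
$\rho(N)=\rho(N,t)$. This does not change when $t$ is replaced by $gt$ with $g\in G$.
If $y$ is a point of a $\Gamma$-set with finitely many $G$-orbits, then
$\Gamma_y=G_y\rtimes_{\Phi_y}\IZ$, where $\Phi_y$ is the first return automorphism.

\begin{lemma}[Basic properties]\label{lem:basic}\
\begin{enumerate}[(i)]
\item The number $\rho(N,u)$ is well defined and additive in short exact sequences.
\item We have $\rho(N,u^n)=n\rho(N,u)$ for $n\ge1$.
\item If $N$ is projective and the norms $\|u^n\|$ are bounded, then $D(u)=0$.
\item If $y$ is as above and the $\IQ\Gamma_y$-module $N_y$ is of type FP over $\IQ G_y$,
then $\rho(\IQ\Gamma\otimes_{\IQ\Gamma_y}N_y)=\rho(N_y)$.
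\item If $G$ is $\FIN$-finite, then $\Phi$ is $\det$-finite and $\rt(\Phi)=\rho(\IQ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{lem:szego}, $D$ is additive for block triangular maps. The alternating
sum vanishes for an endomorphism of a contractible finite projective complex, by the
sequences $0\to Z_i\to C_i\to Z_{i-1}\to0$. Two choices of resolution and lift give a
triangular endomorphism of the cone of a comparison map, so they give the same number.
Additivity follows from the horseshoe lemma.

(ii) Restrict $1-\widetilde u_i$ to $G\rtimes\langle t^n\rangle$. Row and column operations
turn it into the sum of an identity and the operator associated with $u_i^n$.

(iii) We have $0\le nD(u)=D(u^n)\le\dim_G(\ell^2N)\ln(1+\|u^n\|)$.

(iv) Let $k$ be the number of $G$-orbits in $\Gamma y$. Over $G\rtimes\langle t^k\rangle$
the module is a sum of $k$ conjugates of $\IQ G\otimes_{\IQ G_y}N_y$. Induction preserves
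determinants, so (ii) applies.

(v) The $L^2$-chain complex of the mapping torus used in~\cite{HL} is the cone of
$1-\widetilde u_*$, where $u_*$ is induced by a cellular $\Phi$-map of a finite model for
$\underline EG$. Filter by skeleta and use Lemma~\ref{lem:szego} and the sum formula
\cite[Theorem~3.35(1)]{Lu}.
\end{proof}

\section{Determinants on trees}\label{sec:trees}

Let $T$ be a cocompact $G$-tree without inversions and with finite edge stabilisers. It
need not be locally finite. Let $V$ and $E$ be its sets of vertices and edges, and orient
the edges invariantly. For a $G$-set with finite stabilisers, $\sum^G_x$ denotes the sum
over orbit representatives $x$ with weights $1/|G_x|$.

Let $\Sigma$ be a family of non-trivial oriented reduced edge paths, indexed equivariantly
by a $G$-set with finitely many orbits and finite stabilisers. Each edge lies on finitely
many of them. Viewing paths as vectors in $\ell^2(E)$, put
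\[
q=1+\sum_{\sigma\in\Sigma}\sigma\sigma^*,\qquad R=q^{-1},\qquad H(K)=\ln\det R_K .
\]
Here $K\subseteq E$ is finite and a subscript denotes compression. Since $R\le1$, we have
$H\le0$. For an edge $x$ of a path $\sigma=\sigma_-x\sigma_+$ define
\[
\cost_\sigma(x)=H(\sigma_-)+H(\sigma_+)-H(\sigma).
\]

\begin{proposition}\label{pro:weights}
There is a $G$-invariant function $w\ge0$ on non-trivial oriented reduced edge paths such
that, for all $\sigma\in\Sigma$ and all edges $x$ of $\sigma$,
\[
\cost_\sigma(x)\le\sum_{x\subseteq J\subseteq\sigma}w(J),
\qquad\text{and}\qquad
\sumG_Jw(J)\le12\ln{\det}_Gq .
\]
In the first sum $J$ carries the orientation of $\sigma$.
\end{proposition}

We need two lemmas. The first is a form of the loop expansion of determinants, see
Le Jan~\cite{LJ}. The second is a Bethe formula, analogous to Bowen's formula for the
$f$-invariant of a Markov process~\cite{Bo}.

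\begin{lemma}[Loop measure]\label{lem:loops}
There is a $G$-invariant measure $\mu$ on the set of subsets $S\subseteq V$ with the
following property. If $K$ and $K'$ are finite subtrees with a common vertex, then
\[
H(K)+H(K')-H(K\cup K')-H(K\cap K')
=\mu(S\text{ meets }K\text{ and }K'\text{ but not }K\cap K').
\]
\end{lemma}

\begin{proof}
Let $U\subseteq V$ be finite and non-empty. For a real function $\varphi$ on $U$ let
$Q_U(\varphi)$ be the minimum of $\langle q\,d\psi,d\psi\rangle$ over all extensions $\psi$
to $V$ with $d\psi\in\ell^2(E)$. This energy is a sum of squares of differences of values
of $\psi$. Hence $Q_U(|\varphi|)\le Q_U(\varphi)$, and $Q_U$ vanishes exactly on the
constants. So the matrix $\Delta^U$ of $Q_U$ is the Laplacian of a connected weighted graph
on $U$.

Let $e^{-h(U)}$ be the common value of its principal minors of size $|U|-1$. If $U$ is the
vertex set of a subtree $K$, then $Q_U(\varphi)=\langle R_K^{-1}d\varphi,d\varphi\rangle$,
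so $h(U)=H(K)$. Let $\Pi$ be the transition matrix of the random walk on the weighted
graph. For $A\subsetneq U$ the matrix $\Delta^{U\setminus A}$ is a Schur complement of
$\Delta^U$. Expanding $-\ln\det(1-\Pi_A)=\sum_k\frac1k\tr(\Pi_A^k)$, we get
\begin{equation}\label{eq:loops}
h(U\setminus A)-h(U)=\ln\det(\Delta^U)_A
=\sum_{a\in A}\ln\Delta^U_{aa}-\sum_{S\subseteq A,\ |S|\ge2}m_U(S),
\end{equation}
where $m_U(S)\ge0$ is the contribution of the closed walks with vertex set $S$.

M\"obius inversion gives
$m_U(S)=-\sum_{A\subseteq S}(-1)^{|S\setminus A|}h(U\setminus A)$ for $2\le|S|<|U|$. Hence
$m_U(S)=m_{U\cup\{y\}}(S)+m_{U\cup\{y\}}(S\cup\{y\})$ for $y\notin U$. For distinct
vertices $a,b,v$, Kolmogorov's theorem now gives a finite measure on the subsets of $V$
which contain $a$ and $b$ but not $v$. These measures agree on overlaps. They define an
invariant measure $\mu$ with $\mu(S\cap U=S')=m_U(S')$ for $2\le|S'|<|U|$. The formula
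follows from~\eqref{eq:loops}, applied to the vertex set of $K\cup K'$.
\end{proof}

For an edge $e$ let $B_e$ be the finite subtree formed by $e$ and the paths in $\Sigma$
through $e$. For a vertex $v$ put $B_v=\bigcup_{e\ni v}B_e$. A \emph{direction} at $v$ is
an edge $e$ with an orientation $d=(v,v')$, and $\bar d=(v',v)$ is its reverse. Let $K_d$
consist of $e$ and the part of $B_e$ beyond $v'$. As sets of edges,
\[
B_v=\coprod_{d\text{ at }v}K_d,\qquad B_e=K_d\cup K_{\bar d},\qquad
K_d\cap K_{\bar d}=\{e\}.
\]
In particular $B_v$ has finitely many $G_v$-orbits of edges.

\begin{lemma}[Bethe formula]\label{lem:bethe}
We have
\[
\ln{\det}_GR=\sum_{v\in G\backslash V}\ln{\det}_{G_v}R_{B_v}-\sumG_eH(B_e).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:bethe}
\sum_{v\in V}(R_{B_v})^{-1}-\sum_{e\in E}(R_{B_e})^{-1}=q,
\end{equation}
where the matrices are extended by zero. Let $O_d$ be the set of edges in direction $d$
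which are not in $K_d$. A path in $\Sigma$ with an edge in $O_d$ lies in $O_d\cup K_d$.
The Schur complement formula therefore gives
\[
(R_{B_v})^{-1}=q_{B_v}-\sum_{d\text{ at }v}Z_d,\qquad
(R_{B_e})^{-1}=q_{B_e}-Z_d-Z_{\bar d},
\]
with $Z_d=q_{K_d,O_d}(q_{O_d})^{-1}q_{O_d,K_d}$. The terms $Z_d$ cancel
in~\eqref{eq:bethe}. If $q_{xy}\ne0$, the vertices and edges $z$ with $x,y\in B_z$ form the
non-empty finite tree $B_x\cap B_y$. Its Euler characteristic is $1$, which
proves~\eqref{eq:bethe}.

The same identity holds for $1+s(q-1)$ with $0\le s\le1$. Multiply it by the derivative of
$R$ with respect to $s$ and take $\tr_G$. This shows that the two sides of the lemma have
the same derivative. Both vanish at $s=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:weights}]
Given $S\subseteq V$ and $v\notin S$, call a direction $d$ at $v$ \emph{open} if $S$ meets
$K_d$. Let $n_v\le\infty$ be the number of open directions at $v$. We claim that
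\begin{equation}\label{eq:vertex}
\ln{\det}_{G_v}R_{B_v}\le\sideset{}{^{G_v}}\sum_{d\text{ at }v}
\Bigl(H(K_d)-\int_{v\notin S,\ d\text{ open}}\bigl(1-\tfrac1{n_v}\bigr)\,d\mu\Bigr).
\end{equation}
We use a random past, as in Kieffer~\cite{Ki}. Fix a locally finite $G_v$-invariant graph
on the directions at $v$, and colour the directions independently and uniformly by
$1,\dots,k$. Let $K_{<d}$ be the union of the $K_{d'}$ over the neighbours $d'$ of $d$ of
smaller colour. Let $L$ be the operator which subtracts from each vector of $\ell^2(K_d)$
its projection to $\ell^2(K_{<d})$ for the inner product $\langle R\,\cdot,\cdot\rangle$.

The operator $L$ lies in the finite von Neumann algebra of bounded equivariant random
operators on $\ell^2(B_v)$, and $(L-1)^k=0$. So $L^*R_{B_v}L$ has the same determinant as
$R_{B_v}$. By operator concavity of the logarithm, passing to its block diagonal part does
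not decrease the determinant. By Lemma~\ref{lem:loops}, the block of $d$ has logarithmic
determinant
\[
H(K_d\cup K_{<d})-H(K_{<d})=H(K_d)-\mu(v\notin S,\ S\text{ meets }K_d\text{ and }K_{<d}).
\]
Let the graphs exhaust the complete graph and let $k\to\infty$. The probability that a
given open direction has an open neighbour of smaller colour tends to $1-1/n_v$. Fatou's
lemma gives~\eqref{eq:vertex}.

For an edge $e$ with orientation $d=(v,v')$, Lemma~\ref{lem:loops} also gives
\[
H(K_d)+H(K_{\bar d})-H(B_e)=H(e)+\mu(v,v'\notin S,\ d\text{ and }\bar d\text{ open}).
\]
Combining this with~\eqref{eq:vertex} and Lemma~\ref{lem:bethe}, we obtain
\[
\ln{\det}_Gq\ge-\sumG_eH(e)+\sumG_{d=(v,v')}\int_{v\notin S,\ d\text{ open}}
\Bigl(1-\frac1{n_v}-\frac12\,1_{\{v'\notin S,\ \bar d\text{ open}\}}\Bigr)d\mu .
\]
If the indicator equals $1$, then $n_v\ge2$. So the integrand is non-negative. Call $d$
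\emph{terminal} if $v\notin S$, $d$ is open, and either $n_v\ge3$, or $n_v=2$ and
$v'\in S$. In that case the integrand is at least $1/6$. Hence
\begin{equation}\label{eq:terminal}
\ln{\det}_Gq\ge-\sumG_eH(e)+\frac16\sumG_d\mu(d\text{ is terminal}).
\end{equation}

Call $v$ a \emph{node} if $v\in S$ or $n_v\ge3$. An \emph{arc} is a non-trivial oriented
reduced path such that
\begin{itemize}
\item its endpoints are its only nodes;
\item it has a vertex outside $S$;
\item at each such vertex the directions along the path are open.
\end{itemize}
An arc is determined by its first direction $d$. If it starts outside $S$ then $d$ is
terminal, and if it starts in $S$ then $\bar d$ is terminal. Let $w(J)$ be
$\mu(J\text{ is an arc})$, increased by $-H(J)$ if $J$ is a single edge.
Then~\eqref{eq:terminal} gives $\sum^G_Jw(J)\le12\ln\det_Gq$.

Finally let $x=(v,v')$ be an edge of $\sigma\in\Sigma$. Apply Lemma~\ref{lem:loops} to the
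pairs $(\sigma_-,x\sigma_+)$ and $(x,\sigma_+)$. This shows that $\cost_\sigma(x)+H(x)$ is
the measure of the event that $S$ meets both $\sigma_-$ and $\sigma_+$ but does not contain
both $v$ and $v'$. On this event consider the subpath of $\sigma$ through $x$ between
consecutive points of $S$. It has interior vertices, and both directions along $\sigma$
are open at each of them. Cutting it at its nodes produces an arc $J$ with
$x\subseteq J\subseteq\sigma$.
\end{proof}

\section{Cutting a path}\label{sec:path}

Let $X_1,\dots,X_L$ be linearly independent vectors of norm at most $1$ in a real Hilbert
space. For a set $K$ of indices let $H(K)$ be the logarithm of the Gram determinant, and
let $X_K=\sum_{i\in K}X_i$. As before, put $\cost(x)=H([1,x))+H((x,L])-H([1,L])$. The next
lemma says that if all partial sums are short, few cuts are cheap. It is a non-stationary
relative of the logarithmic divergence in the strong Szeg\H{o} theorem for symbols with a
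zero.

\begin{lemma}\label{lem:path}
Let $M\ge1$ and suppose $\|X_K\|^2\le M$ for all intervals $K$. Then the Shannon entropy of
any probability vector $p$ on $\{1,\dots,L\}$ satisfies
\[
\Ent(p)\le700\sum_xp_x\cost(x)+3\ln M+C,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Write $I(A;B\mid Z)=H(A\cup Z)+H(B\cup Z)-H(A\cup B\cup Z)-H(Z)$, and use the same notation
for other independent families of vectors. This is twice a Gaussian conditional mutual
information. So it is non-negative, monotone in the spans of $A$ and $B$, and satisfies
the chain rule. Put $g(i,i)=-H(\{i\})\ge0$ and $g(i,j)=I(i;j\mid(i,j))$ for $i<j$.
Telescoping gives $-H(K)=\sum_{[i,j]\subseteq K}g(i,j)$ for intervals $K$. Hence
\begin{equation}\label{eq:g}
\cost(x)=\sum_{[i,j]\ni x}g(i,j),\qquad I(A;B\mid Z)=\sum_{i\in A,\ j\in B}g(i,j)
\end{equation}
for consecutive intervals $A,Z,B$.

Suppose that $3\cdot4^d$ indices have cost at most $s$, and mark them. Divide $[1,L]$ into
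intervals with one marked index each, the blocks of level $0$. Group them in fours
repeatedly to get blocks of levels $1,\dots,d$. Let $B$ be a block inside the middle block
of level $d$. Let $B^\pm$ be its neighbours of the same level and
$\widehat B=B^-\cup B\cup B^+$. Let $a(B)$ be the logarithm of the squared distance from
$X_B$ to the span of the $X_i$ with $i\in\widehat B\setminus B$.

At level $d$ we have $a(B)\le\ln M$. At level $0$ we have $a(B)\ge-s$. Indeed, for the
marked index $x\in B$, the squared distance from $X_x$ to the span of all other $X_i$ is at
least $e^{-\cost(x)}$.

Let $B=B_1\cup\dots\cup B_4$ have level $k\ge1$. Let $\varepsilon=\varepsilon(B)$ be the
sum of the $g(i,j)$ over those $[i,j]\subseteq\widehat B$ which contain a block of level
$k-1$. We claim that
\begin{equation}\label{eq:step}
a(B)\ge\tfrac14\sum_{l=1}^4a(B_l)+\tfrac12-5\varepsilon .
\end{equation}
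Let $N^-$ and $N^+$ be the parts of $\widehat B$ to the left and right of $\widehat B_l$.
Replacing $\widehat B_l$ by $\widehat B$ in the definition of $a(B_l)$ lowers it by
\begin{align*}
I(X_{B_l};N^-\cup N^+\mid B_l^-\cup B_l^+)
&\le I(B_l^-\cup B_l;N^+\mid B_l^+)\\
&\qquad+I(N^-;B_l\cup B_l^+\cup N^+\mid B_l^-),
\end{align*}
which is at most $2\varepsilon$ by~\eqref{eq:g}. Let $Y_1,Y_3$ be the components of
$X_{B_1},X_{B_3}$ orthogonal to the $X_i$ with $i\in\widehat B\setminus(B_1\cup B_3)$. Then
$\ln\|Y_l\|^2\ge a(B_l)-2\varepsilon$.

Let $\gamma$ be the absolute value of the cosine of the angle between $Y_1$ and $Y_3$. By
the chain rule, $-\ln(1-\gamma^2)$ is at most the information, given $B_2$, between the two
components of $\widehat B\setminus B_2$. This is at most $\varepsilon$. Thus
$\ln(1-\gamma)\ge-\varepsilon-\sqrt\varepsilon\ge-\frac18-3\varepsilon$. Since
\[
e^{a(B)}\ge\|Y_1+Y_3\|^2\ge2(1-\gamma)\|Y_1\|\|Y_3\|,
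\]
we get $a(B)\ge\frac12(a(B_1)+a(B_3))+\frac12-5\varepsilon$. The same holds for $B_2$ and
$B_4$, and~\eqref{eq:step} follows.

Iterating~\eqref{eq:step} gives
\[
\ln M+s\ge\frac d2-5\sum_{k=1}^d4^{k-d}\sum_{B\text{ of level }k}\varepsilon(B).
\]
An interval $[i,j]$ with $\nu$ marked indices occurs only at levels with $4^{k-1}\le\nu$,
and for at most three blocks of each level. So $g(i,j)$ has coefficient at most
$16\nu4^{-d}$ in the double sum. By~\eqref{eq:g} the double sum is at most $48s$, and
$d\le2\ln M+482s$.

Consequently at most $12M^3e^{670s}$ indices have cost at most $s$. Hence
$\sum_xe^{-700\cost(x)}\le e^CM^3$ for an absolute $C$, and Jensen's inequality finishes
the proof.
\end{proof}

\section{A thick-thin decomposition}\label{sec:thick}

Let $\Omega=(0,1)$. In this section intervals are open and contained in $\Omega$. Let
$\calg$ be a groupoid of germs of increasing affine maps between points of $\Omega$,
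containing all identities. Two intervals are \emph{equivalent} if all germs of the
increasing affine bijection between them lie in $\calg$. An increasing affine map $\alpha$
of the line is a \emph{symmetry} of an interval $U$ if its germ at $y$ lies in $\calg$
whenever $y,\alpha y\in U$. Its \emph{displacement} on $U$ is $\sup_{y\in U}|\alpha y-y|$.
We call $\calg$ \emph{discrete} if all slopes lie in $\lambda^\IZ$ for some $\lambda>1$,
and no interval has arbitrarily short non-trivial translations as symmetries.

\begin{proposition}\label{pro:measure}
Let $\calg$ be discrete. There are a non-atomic probability measure $\pi$ on $\Omega$ and a
non-increasing function $\beta\ge0$ on $(0,\infty)$, with $\beta(r/8)\le\beta(r)+1$, such
that the following hold.
\begin{enumerate}[(i)]
\item Any subdivision of $\Omega$ into finitely many intervals of length at most $r$ has
$\pi$-entropy at least $\beta(r)\ln2-O(1)$.
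\item Let $\calj$ be a set of pairwise equivalent intervals whose endpoints lie in an
$r$-separated set. Then $\sum_{J\in\calj}\pi(J)\le C_0\,\beta(r^2)+O(1)$.
\end{enumerate}
The constant $C_0$ is absolute. The terms $O(1)$ may depend on $\calg$.
\end{proposition}

The proof uses the periodicity argument of Fine and Wilf~\cite{FW} and the commutator
argument behind the Zassenhaus and Margulis lemmas. The construction of $\pi$ is modelled
on the nested interval construction of badly approximable numbers, compare
Schmidt~\cite{Sch}.

\subsection{Thin intervals}

\begin{lemma}\label{lem:sym}\
\begin{enumerate}[(i)]
\item Let $\alpha$ and $\alpha'$ be commuting symmetries of $U$ and $U'$ which move all
points of $U\cup U'$ to the right. If $y,\alpha\alpha'y\in U\cap U'$ for some $y$, then
both are symmetries of $U\cup U'$.
\item Two symmetries of $U$ with displacement at most $10^{-3}|U|$ commute.
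\end{enumerate}
\end{lemma}

\begin{proof}
(i) In a linear or logarithmic coordinate the maps are translations by $p$ and $p'$, and
$U\cap U'$ is longer than $p+p'$. A segment $[z,z+p]\subseteq U\cup U'$ lies in $U$ or in
$U'$. In the second case successive applications of $\alpha'$ or of its inverse move it
within $U'$ into $U\cap U'$. So the germ of $\alpha$ at $z$ lies in $\calg$. The argument
for $\alpha'$ is the same.

(ii) Otherwise their commutator is a non-trivial translation $\tau$ of length at most
$|U|/100$, which is a symmetry of the middle half of $U$. One of the two maps, say
$\alpha$, has slope $s$ with $0<|s-1|<\frac12$. Then $\alpha\tau\alpha^{-1}\tau^{-1}$ is a
translation $|s-1|$ times as long as $\tau$. It is a symmetry of the middle third of $U$,
hence of the middle half by~(i). Repeating this contradicts discreteness.
\end{proof}

Put $\eta=10^{-6}$ and $\delta=10^{-14}$. An affine map is \emph{weak} if it is not the
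identity and its slope lies in $[e^{-\delta},e^\delta]$. A weak map fixing $o$ moves a
point $y$ by at most $2\delta|y-o|$. An interval $U$ is \emph{periodic} if it has a weak
symmetry $\alpha$ with $0<\alpha y-y\le\eta|U|$ on $U$. An interval is \emph{thin} if it is
periodic, or if some point $o$ divides it into two intervals which are periodic by means
of symmetries fixing $o$. Otherwise it is \emph{thick}. Note that an interval $B$ with a
weak symmetry of displacement at most $\eta|B|/2$ is thin.

A \emph{chain} is a finite sequence of intervals $B_i$ whose left and right endpoints
increase, with $|B_i\cap B_{i+1}|\ge\frac1{100}\max(|B_i|,|B_{i+1}|)$.

\begin{lemma}\label{lem:chain}
For a chain of thin intervals $B_i$, the symmetries witnessing thinness lie in a single
one-parameter group. Remove its fixed point, if there is one, from $\bigcup B_i$, and let
$U$ be a component. The smallest of the symmetries belonging to the non-empty intervals
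$U\cap B_i$ is a symmetry of $U$. In particular $\bigcup B_i$ is thin.
\end{lemma}

\begin{proof}
After removing at most two dividing points, $B_i\cap B_{i+1}$ has a component of length at
least $\frac1{300}\max(|B_i|,|B_{i+1}|)$. Lemma~\ref{lem:sym}(ii) applies there, and
commuting non-trivial increasing affine maps lie in the same one-parameter group.
Consecutive non-empty intervals $U\cap B_i$ overlap either in $B_i\cap B_{i+1}$ or in an
interval ending at the fixed point. In both cases Lemma~\ref{lem:sym}(i) applies, and the
claim follows by induction.
\end{proof}

There are two consequences. First, a thick interval $B$ contains a thick interval of
length $|B|/8$, since it is the union of a chain of intervals of that length. Second, every
interval contains a thick one. Otherwise chains of short intervals would give non-trivial
symmetries of arbitrarily small displacement on its left or its right third, contradicting
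discreteness.

\subsection{Construction of the measure}

Put $r_k=8^{-k}r_0$. Let $\Omega_k$ be the set of points which, for every $j\ge k$, lie in
the closure of a thick interval of length $r_j$. The closure of any thick interval of
length $r_k$ meets $\Omega_k$. So we can choose $r_0$ and $x_0\in\Omega_0$ with $x_0$ at
distance at least $10r_0$ from $\partial\Omega$.

Define a random process with states $(x,k)$, where $x\in\Omega_k$, starting at $(x_0,0)$.
\begin{itemize}
\item Suppose some $x'\in\Omega_{k+3}$ satisfies $r_{k+2}\le|x-x'|\le r_k$. Fix one, and
move to $(x,k+3)$ or $(x',k+3)$ with equal probability. The process \emph{branches} at $k$.
\item Otherwise move to $(x,k+1)$. The level $k$ is \emph{quiet}.
\end{itemize}
The points converge to a limit $\xi$, and $|\xi-x|\le2r_k$ for every state $(x,k)$ visited.
Let $\pi$ be the law of $\xi$. Let $b(r)$ be the number of branchings at levels $k$ with
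$r_k\ge r$, and put $\beta(r)=\IE\,b(r)$.

Two trajectories which separate at level $k$ have limits at least $r_{k+2}/2$ apart. So a
cell of length at most $r$ containing $\xi$ determines all choices made at levels with
$r_k>128r$. This proves Proposition~\ref{pro:measure}(i).

Among any three consecutive levels one is visited. Hence, for $r\le r_0$, the interval
$(\xi-r,\xi+r)$ contains a thick interval of length at least $8^{-4}r$. It follows that:
\begin{enumerate}
\item[(T1)] $(\xi-r,\xi+r)$ has no weak symmetry of displacement at most $8^{-5}\eta r$.
In particular it has no weak symmetry which fixes a point within $2r$ of $\xi$.
\item[(T2)] No point $o$ divides $(\xi-r,\xi+r)$ into two intervals which both have weak
symmetries fixing $o$.
\end{enumerate}

Suppose that the levels $k_1,\dots,k_2$ are quiet, with current point $x$. For each such
$k$, all intervals of length $r_{k+3}$ in $(x+r_{k+2},x+r_k)$ are thin. A chain of these
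covers $(x+r_{k_2+2},x+r_{k_1})$. By Lemma~\ref{lem:chain}, after removing at most one
point $o^+$, each component of this interval has a weak symmetry $\alpha$ with
\begin{equation}\label{eq:quiet}
0<\alpha y-y\le\eta|y-x|/8 .
\end{equation}
The same holds to the left of $x$, with a point $o^-$.

Such a stretch cannot be infinite. If it were, then $\xi=x$, and we let $k_2\to\infty$ with
nested chains. The one-parameter group on the right cannot consist of translations,
by~\eqref{eq:quiet} and discreteness. So it consists of dilations. As the slopes lie in
$\lambda^\IZ$, the smallest symmetry on the component adjacent to $x$ is eventually
constant, and by~\eqref{eq:quiet} it fixes $x$. The same holds on the left, contradicting
(T2). Thus every trajectory branches infinitely often, and $\pi$ has no atoms.

\subsection{Counting equivalent intervals}

\begin{proof}[Proof of Proposition~\ref{pro:measure}(ii)]
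Fix a trajectory. We show that at most $C_0b(r^2)+O(1)$ members of $\calj$ contain $\xi$.
Taking expectations then proves the assertion. By symmetry it suffices to count the members
$J=(a,z)\ni\xi$ with $z-\xi\ge\xi-a$. Call a finite set of pairwise equivalent intervals
with this property a \emph{right family}.

\smallskip
\emph{Step 1: comparable lengths.} For $s\le r_0$, the number of members of a right family
with length in $[s/2,s]$ is bounded by an absolute constant.

Fix a large $n$ and a small $\varepsilon$. If there are enough members, then $n$ of them,
say $J_i=(a_i,z_i)$ with $a_1\le\dots\le a_n$, have corresponding endpoints within
$\varepsilon s$ of each other. The equivalences between them commute, by
Lemma~\ref{lem:sym}(ii) applied to $\bigcap J_i$. Put $r'=\xi-a_1$ and choose $i$ with
$a_{i+1}-a_i\le r'/(n-1)$. The equivalence $\psi\colon J_i\to J_{i+1}$ is a weak symmetry
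of $J_i$. It commutes with the equivalence $J_i\to J_1$, so it is a symmetry of $J_1$ as
well. Its displacement on $(\xi-r',\xi+r')\subseteq J_1$ is at most
$(1/(n-1)+O(\varepsilon))r'$. This contradicts (T1) for suitable absolute $n$ and
$\varepsilon$.

Applying (T1) with radius $\min(r',r_0)$, the same argument bounds the number of members
longer than $r_0$ in terms of $r_0$. We discard these.

\smallskip
\emph{Step 2: zones.} Let $k_1,\dots,k_2$ be a maximal quiet stretch with point $x$. From
$[100r_{k_2},r_{k_1}/100]$ remove the numbers within a factor $100$ of $|o^+-x|$ or
$|o^--x|$. At most three ranges remain, and we call them \emph{zones}. The range
$[r^2,r_0]$ is covered by zones and ranges $[s/2,s]$, whose total number is at most an
absolute multiple of $1+b(r^2)$. By Step~1 we are done for any right family with lengths in
$[r^2,r_0]$ which is \emph{tame}, meaning that its lengths in any one zone differ by a
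factor less than $10$.

For a zone $[s_0,s_1]$ we have $|\xi-x|\le s_0/400$. By~\eqref{eq:quiet} the interval
$U=(\xi+s_0/20,\xi+2s_1)$ has a weak symmetry $\alpha$ with $0<\alpha y-y\le\eta|y-\xi|$.
So does its mirror image about $\xi$.

\smallskip
\emph{Step 3: two intervals in one zone.} Let $J_i=(a_i,z_i)\ni\xi$, for $i=1,2$, be
equivalent intervals with lengths in this zone. Suppose $|J_2|\ge10|J_1|$ and
$z_i-\xi\ge|J_i|/5$. Let $o$ be the fixed point of the contraction $\psi\colon J_2\to J_1$.
Then $o\le\xi+s_0/20$, the map $\alpha$ fixes $o$, and $\alpha$ is a symmetry of
$(\max(a_1,o),z_1)$.

To see this, let $W_i\subseteq U$ be the last tenth of $J_i$. Both $\alpha$ and
$\psi\alpha\psi^{-1}$ are symmetries of $W_1$ of displacement at most $10\eta|W_1|$, so
they commute. Suppose $\alpha$ is a translation. Then $\psi\alpha\psi^{-1}$ is at least ten
times shorter, and is a symmetry of $U$ by Lemma~\ref{lem:sym}(i). Repeating this
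contradicts discreteness. So $\alpha$ is a dilation, and its fixed point is fixed by
$\psi$. Since $z_1<z_2$, we have $o<z_1$. Since $o\notin U$, we get $o\le\inf U$.

Let $y\ge\max(a_2,o)$ be least such that $\alpha$ is a symmetry of $(y,z_2)$. Then
$y\le\inf U$. Conjugating by $\psi$ shows that $\alpha$ is a symmetry of $(\psi y,z_1)$.
Both intervals contain $W_1$, so $\alpha$ is a symmetry of their union. By minimality
$y=\max(a_2,o)$, and therefore $\psi y=\max(a_1,o)$.

\smallskip
\emph{Step 4: families which are not tame.} If a right family is not tame, there is
$\theta\in(0,\frac14)$ with the following property. For every member $J=(a,z)$, putting
$o_J=a+\theta|J|$, the interval $(o_J,z)$ has a weak symmetry fixing $o_J$.

Choose members $J_1,J_2$ as in Step~3. Suppose $o<\xi$, and put $r'=\xi-\max(a_1,o)$. If
$o\le a_1$, then $\xi-o>a_2-o\ge10(a_1-o)$. So in any case $\xi-o\le2r'$. By Step~3,
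$\alpha$ is a symmetry of $(\xi-r',\xi+r')$, contradicting (T1). Hence
$\xi\le o\le\xi+|J_1|/20$. Put $\theta=(o-a_i)/|J_i|>0$, which does not depend on $i$.

If $\theta\ge\frac14$, then $\xi-a_i\ge|J_i|/5$. The mirror image of Step~3 then gives a
weak symmetry of $(a_1,o)$ fixing $o$. This contradicts (T2) with radius $|J_1|/5$. So
$\theta<\frac14$. The required property holds for $J_1$, and passes to all members by
conjugation.

\smallskip
\emph{Step 5: conclusion.} Suppose that the right family taken from $\calj$ is not tame.
In Step~4 we have $a_1-a_2=\theta(|J_2|-|J_1|)>0$, so $\theta\ge r$ by separation. Every
member satisfies $\xi\le o_J$, as otherwise (T1) would fail for the radius $\xi-o_J$. Hence
the intervals $J^*=(a,a+4\theta|J|)$ form a right family of the same size, with lengths in
$[r^2,r_0]$.

This family is tame. Otherwise Step~4 would give the last half of $J^*$ a weak symmetry
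fixing a point of $J^*$ strictly to the left of $o_J$. It also has one fixing $o_J$. The
two do not commute, contrary to Lemma~\ref{lem:sym}(ii). Step~2 now finishes the proof.
\end{proof}

\section{$L^2$-torsion of a train track map}\label{sec:track}

Let $T$ be as in Section~\ref{sec:trees}, and let $f\colon T\to T$ be a $\Phi$-map sending
vertices to vertices. Let $\cale$ be a $G$-invariant set of edges such that $f^n(e)$ is a
reduced path with edges in $\cale$ for all $e\in\cale$ and $n\ge1$. Suppose that the
transition matrix on $G\backslash\cale$ is irreducible, with Perron--Frobenius eigenvalue
$\lambda>1$. Let $u$ be the induced endomorphism of $\IQ[\cale]$.

The group $\Phi^n(G_e)$ fixes $f^n(e)$. By irreducibility, all stabilisers of edges in
$\cale$ therefore have the same order $\kappa$, and every edge of $f^n(e)$ has stabiliser
exactly $\Phi^n(G_e)$.

\begin{theorem}\label{the:track}
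There is an absolute constant $c_1>0$ such that $D(u)\ge c_1/\kappa$.
\end{theorem}

Give the edges in $\cale$ invariant lengths for which $f$ stretches uniformly by
$\lambda$. Normalise so that some edge $e_0\in\cale$ has length $1$, and identify its
interior with $\Omega$. Let $\calg$ consist of the germs of increasing affine maps $\psi$
which satisfy $f^j\psi=gf^i$ for some $i,j\ge0$ and $g\in G$. This is a groupoid, and such
a germ has slope $\lambda^{i-j}$.

\begin{lemma}\label{lem:discrete}
The groupoid $\calg$ is discrete.
\end{lemma}

\begin{proof}
Suppose that some interval has arbitrarily short translations as symmetries, and let $W$
be its closed middle third. By irreducibility there are $k\ge1$, $g\in G$ and an affine
map $\psi\colon\Omega\to W$ with $f^k\psi=g$ on $\Omega$. Choose one of the translations,
of length $0<p\le|\psi W|/100$.

By compactness there is $n$ such that $f^n(y+p)=af^n(y)$ holds locally on $W$, with
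$a\in G$. The local choices of $a$ differ by elements fixing an edge of $f^n(e_0)$, and
such elements fix all of $f^n(e_0)$. So one element $a$ works throughout $W$. It is
hyperbolic, and its axis $A$ is covered by overlapping translates of $f^n(W)$. Thus all
edges of $A$ have the same stabiliser, and $f^k$ maps $A$ onto the axis of $a_1=\Phi^k(a)$
by a homothety of ratio $\lambda^k$.

The line $\Phi^n(g)A$ is the axis of a conjugate $a_2$ of $a$. It shares with $f^kA$ the
segment $f^{n+k}(\psi W)$, which is at least $100$ times as long as either translation
length. So $[a_1,a_2]$ fixes a common edge, and hence fixes both axes pointwise. Then
$a_1a_2a_1^{-1}$ has the same axis as $a_2$. So $a_1$ preserves that axis, and
$f^kA=\Phi^n(g)A$.

Since edge stabilisers are finite, the stabiliser $G_A$ of $A$ is the commensurator of
$\langle a\rangle$. As $\Phi$ is an automorphism, $f^kA$ has stabiliser $\Phi^k(G_A)$. The
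least positive translation length in this group is $\lambda^k$ times that in $G_A$. But the
two groups are conjugate, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:track}]
Take $\pi$ and $\beta$ from Proposition~\ref{pro:measure}. Implied constants below may
depend on $f$. Let $\sigma_j=f^j(e_0)$, and let $\pi_j$ be the probability vector on its
edges induced by $\pi$.

Fix a $G$-orbit $\mathcal O$ of oriented paths. Its occurrences in
$\sigma_1,\dots,\sigma_{2n}$ pull back to distinct, pairwise equivalent intervals in
$\Omega$. Their endpoints are mapped to vertices by $f^{2n}$. By
Proposition~\ref{pro:measure}(ii),
\begin{equation}\label{eq:mult}
\sum_{j=1}^{2n}\ \sum_{J\in\mathcal O,\ J\subseteq\sigma_j}\pi_j(J)
\le C_0\beta(\lambda^{-4n})+O(1),
\end{equation}
uniformly in $\mathcal O$. Summed over the finitely many orbits of oriented edges, the left
side equals $2n$. So the finite number
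$\overline\beta=\limsup_n\beta(\lambda^{-n})/n$ is positive.

Apply Proposition~\ref{pro:weights} to the paths $f^k(e)$ with $e\in\cale$ and
$1\le k\le2n$. Then $q$ equals $q_{2n}$ on $\ell^2(\cale)$ and the identity on the other
edges. By Lemma~\ref{lem:szego}, the sum of $w$ over representatives of the orbits of paths
in $\cale$ is at most $12\kappa(4nD(u)+o(n))$.

Each path $\sigma=f^k(e)$ with $0\le k\le2n$ satisfies $\sigma\sigma^*\le q$. So it has
norm at most $1$ for the inner product $\langle R\,\cdot,\cdot\rangle$. Any edge subpath of
$\sigma_j$, where $j\le2n$, is a concatenation of $O(n)$ such paths or their reverses.
Indeed, among the maximal pieces of the iterated subdivision of $\sigma_j$ which it
contains, there are boundedly many for each $k$. Hence Lemma~\ref{lem:path} applies to the
edges of $\sigma_j$ with $M=O(n^2)$. For $n<j\le2n$, together with
Proposition~\ref{pro:measure}(i), it gives
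\[
\beta(\lambda^{-n})\ln2-O(1)\le\Ent(\pi_j)
\le700\sum_{J\subseteq\sigma_j}w(J)\pi_j(J)+O(\ln n).
\]
Sum over these $n$ values of $j$ and use~\eqref{eq:mult}:
\[
n\beta(\lambda^{-n})\ln2
\le8400\,\kappa\bigl(4nD(u)+o(n)\bigr)\bigl(C_0\beta(\lambda^{-4n})+O(1)\bigr)+O(n\ln n).
\]
Divide by $n^2$ and take upper limits. We obtain
$\overline\beta\ln2\le16\cdot8400\,C_0\,\kappa D(u)\,\overline\beta$. Now cancel
$\overline\beta$.
\end{proof}

\section{Computations for relatively hyperbolic groups}

Let $G$, $\calp$ and $\Phi$ be as in the introduction. The group $G$ is $\FIN$-finite by
\cite[Section~7.3]{HL}, so $\Phi$ is $\det$-finite by Lemma~\ref{lem:basic}(v).

\subsection{Decompositions}

We use the following results of Guirardel and Levitt, see \cite[Sections~2--4]{GL15} and
\cite[Corollary~9.20]{GL17}. The Stallings--Dunwoody deformation space relative to $\calp$
exists and is $\Phi$-invariant. Each factor is relatively quasiconvex. It is hyperbolic and
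one-ended relative to the peripheral subgroups which it contains.

If $G$ is relatively one-ended and not itself peripheral, then $\Gamma$ acts on its
canonical JSJ tree. This tree is $G$-cocompact and bipartite, with infinite edge groups and
relatively quasiconvex vertex groups. Vertices of one kind have distinct maximal elementary
stabilisers, which are peripheral or two-ended. Vertices $v$ of the other kind are rigid or
flexible.
\begin{itemize}
\item If $v$ is rigid, then $\Phi_v$ has finite order in $\Out(G_v)$.
\item If $v$ is flexible, then $G_v$ maps with finite kernel onto the fundamental group of
a compact hyperbolic $2$-orbifold, and $\Phi_v$ preserves the boundary subgroups. Incident
edge groups, and infinite intersections with peripheral subgroups, lie in boundary
subgroups.
\end{itemize}

By a theorem of Lyman~\cite{Ly}, some cocompact tree $T$ with finite edge stabilisers in
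the Stallings--Dunwoody deformation space carries a $\Phi$-equivariant relative train track
map $f$. We need the following properties. The edges are divided into finitely many
ordered $G$-invariant strata, and $f$ maps each edge into its own and lower strata. The
transition matrix of a stratum is zero, a permutation matrix, or irreducible with
Perron--Frobenius eigenvalue greater than $1$. In the last case the stratum $\cale$ is
\emph{exponentially growing}, and no edge of $\cale$ cancels when $f^n(e)$ is tightened,
for $e\in\cale$. After collapsing the lower strata we are then in the setting of
Section~\ref{sec:track}.

\subsection{The decomposition formula}

\begin{proof}[Proof of Theorem~\ref{the:formula}]
Apply Lemma~\ref{lem:basic} to the sequence $0\to\IQ[E]\to\IQ[V]\to\IQ\to0$ of $T$, with
the maps induced by $f$. The vertices with infinite stabiliser correspond to the factors
and are permuted by $f$. They contribute $\sum\rt(\Phi_F)$, where $F$ runs through the
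$\Phi$-orbits of conjugacy classes of factors.

Consider the quotient of $\IQ[V]$ by these vertices, or the block of a stratum which is not
exponentially growing. There each power of $f$ sends a basis element to a basis element, up
to sign, or to zero. The number of preimages of a basis element is bounded, as there are
finitely many orbits and the stabilisers are finite. So these blocks contribute nothing, by
Lemma~\ref{lem:basic}(iii). Hence
\[
\rt(\Phi)=\sum_F\rt(\Phi_F)-\sum_\cale D(\cale).
\]

Each peripheral subgroup lies in a unique factor. It remains to treat the case where $G$ is
relatively one-ended and not peripheral. A conjugate of a peripheral subgroup which is not
a vertex group of the JSJ tree fixes a unique vertex, and this vertex is non-elementary.
Attach a leaf there for it. We get a bipartite $\Gamma$-tree. Let $\cals$ be its set of
elementary vertices, including the new leaves. If $\cals$ is empty, then $G$ is rigid or
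flexible, and the formula is clear. Otherwise, since the graph is a tree, we have an exact
sequence
\[
0\to\bigoplus_{v\notin\cals}N_v\to\IQ[\cals]\to\IQ\to0,\qquad
N_v=\ker\bigl(\IQ[\operatorname{link}v]\to\IQ\bigr).
\]
The last two modules are of type FP over $\IQ G$. Hence so is the first, and so is its
summand $\IQ G\otimes_{\IQ G_v}N_v$. Induction is exact and reflects finite generation and
projectivity. Thus $N_v$ is of type FP over $\IQ G_v$.

Automorphisms of two-ended groups have finite outer order and hence torsion zero. So
$\rho(\IQ[\cals])=\sum_P\rt(\Phi_P)$. If $v$ is flexible, the stabilisers in its link are
two-ended, and so $\rho(N_v)=-\rt(\Phi_v)$. If $v$ is rigid, some element of $\Gamma_v$
with positive image in $\IZ$ centralises $G_v$. It fixes the link, because an infinite
elementary group lies in a unique maximal one. So $\rho(N_v)=0$ by
Lemma~\ref{lem:basic}(ii) and~(iii). The formula follows from Lemma~\ref{lem:basic}(i)
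and~(iv).
\end{proof}

\subsection{Growth and the gap}

Let $Q$ be a flexible subgroup. Then $\Gamma_Q=Q\rtimes_{\Phi_Q}\IZ$ has a normal subgroup
of finite index which is the fundamental group of a bundle $M$ over the circle, with
orientable surface fibre and orientation preserving monodromy. Compare
\cite[Section~7.4]{HL}. Call $Q$ \emph{active} if this monodromy has a pseudo-Anosov piece.

\begin{lemma}\label{lem:surface}
There is an absolute $c_2>0$ such that $\rt(\Phi_Q)\le-c_2/m(G)$ if $Q$ is active. If $Q$
is not active, then $\rt(\Phi_Q)=0$.
\end{lemma}

\begin{proof}
By~\cite{LS}, the number $-6\pi[\Gamma_Q:\pi_1M]\,\rt(\Phi_Q)$ is the total volume of the
hyperbolic pieces of $M$. These exist exactly when $Q$ is active. Let $M_0$ be one of them,
and let $\Lambda\le\Gamma_Q$ be the stabiliser of a corresponding vertex in the JSJ tree of
$M$. The orbit of $M_0$ contributes $\operatorname{vol}(M_0)/[\Lambda:\pi_1M_0]$ to
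$-6\pi\rt(\Phi_Q)$. By Mostow--Prasad rigidity, $\Lambda$ maps with finite kernel onto a
lattice in $\operatorname{Isom}(\mathbb H^3)$. The contribution is the covolume of this
lattice divided by the order of the kernel. The kernel lies in $G$, and the covolume has an
absolute positive lower bound~\cite{KM}.
\end{proof}

\begin{lemma}\label{lem:growth}
If there is an exponentially growing stratum or an active flexible subgroup, then
$|\Phi^n(g)|$ grows exponentially for some $g$. Otherwise it is polynomially bounded for
every $g$.
\end{lemma}

\begin{proof}
Let $\cale$ be exponentially growing, and collapse the lower strata. Some path $f^k(e)$
with $e\in\cale$ crosses two distinct edges $x$ and $gx$ with the same orientation. Then
$g$ is hyperbolic and every $f^n$ is injective on its axis. So the translation length of
$\Phi^n(g)$ grows like $\lambda^n$. It is at most a constant times $|\Phi^n(g)|$, since
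peripheral subgroups are elliptic.

Let $Q$ be active. The intersection numbers of the iterates of a suitable curve with a
fixed simple closed curve grow exponentially. Up to a constant factor they bound from below
the length in $Q$ relative to the boundary subgroups. Relatively quasiconvex subgroups are
undistorted for the relative metrics \cite[Section~10]{Hr}. So we again have exponential
growth in $G$.

Now suppose that neither occurs. Call a subgroup of $G$ with a first return automorphism
$\Psi$ \emph{polynomial} if $|\Psi^n(g)|$ is polynomially bounded for all its elements $g$.
This is unaffected by taking powers of $\Psi$ or composing with inner automorphisms.
Peripheral, two-ended and rigid vertex groups are polynomial. So are the flexible ones,
since a power of $\Psi$ acts as a multitwist on a characteristic surface subgroup of finite
index, and trivially on the quotient.

It therefore suffices to pass from the vertex groups of a tree to the whole group. We give
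the argument for $G$ and $T$. It applies in the same way to a factor and its JSJ tree, and
is used there first.

Choose a free $G$-set $Y$ with an equivariant map $Y\to V$ which is bijective on orbits.
Lift $f$ to a $\Phi$-map $F$ of $Y$. Give $Y$ the invariant pseudometric induced by
$|\cdot|$ and a choice of orbit representatives. Write $y\sim y'$ if the distance between
$F^ny$ and $F^ny'$ is polynomially bounded. This is a $G$-invariant equivalence relation.

Points over the same vertex are equivalent. Indeed, the vertex is eventually periodic
modulo $G$, and the stabiliser of a periodic vertex is finite or polynomial. Points over
the two ends of an edge $e$ are equivalent, by induction on the strata. For $f(e)$ contains
at most one edge of the stratum of $e$, so each step adds only a polynomially bounded
amount to the distance. Hence all points are equivalent. From $y\sim Fy$ we see that $F^ny$
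is at polynomially bounded distance from $y$. From $y\sim gy$ we then see that
$|\Phi^n(g)|$ is polynomially bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:gap}]
Put $c=\min(c_1,c_2)$. By Theorem~\ref{the:track} and Lemma~\ref{lem:surface}, every
exponentially growing stratum and every active flexible subgroup contributes at most
$-c/m(G)$ to the formula of Theorem~\ref{the:formula}. The other flexible subgroups
contribute zero. Now apply Lemma~\ref{lem:growth}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Discard the virtually cyclic peripheral subgroups. The conjugates of the remaining ones are
exactly the maximal virtually polycyclic subgroups which are not virtually cyclic. So every
automorphism permutes them. They are infinite and amenable, hence $\det$-$L^2$-acyclic, and
$\rt(\Phi_P)=0$ by \cite[Theorem~5.3]{HL}. Theorem~\ref{the:gap} now gives the result. If
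$G$ is hyperbolic, we take $\calp$ to be empty, so that $|\cdot|$ is the ordinary word
length.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} L.~Bowen, \emph{Non-abelian free group actions: Markov processes, the
Abramov--Rohlin formula and Yuzvinskii's formula}, Ergodic Theory Dynam. Systems
\textbf{30} (2010).

\bibitem{Cl17} M.~Clay, \emph{$\ell^2$-torsion of free-by-cyclic groups}, Q. J. Math.
\textbf{68} (2017).

\bibitem{Cl21} M.~Clay, \emph{Chain flaring and $L^2$-torsion of free-by-cyclic groups},
arXiv:2107.09775.

\bibitem{FW} N.~J. Fine and H.~S. Wilf, \emph{Uniqueness theorems for periodic functions},
Proc. Amer. Math. Soc. \textbf{16} (1965).

\bibitem{GL15} V.~Guirardel and G.~Levitt, \emph{Splittings and automorphisms of relatively
hyperbolic groups}, Groups Geom. Dyn. \textbf{9} (2015).

\bibitem{GL17} V.~Guirardel and G.~Levitt, \emph{JSJ decompositions of groups},
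Ast\'erisque \textbf{395} (2017).

\bibitem{Hr} G.~C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for
countable groups}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem{HL} S.~Hughes and W.~L\"uck, \emph{$L^2$-torsion of automorphisms},
arXiv:2510.20959.

\bibitem{KM} D.~A. Kazhdan and G.~A. Margulis, \emph{A proof of Selberg's hypothesis},
Mat. Sb. \textbf{75} (1968).

\bibitem{Ki} J.~C. Kieffer, \emph{A generalized Shannon--McMillan theorem for the action of
an amenable group on a probability space}, Ann. Probab. \textbf{3} (1975).

\bibitem{LJ} Y.~Le Jan, \emph{Markov loops, determinants and Gaussian fields},
arXiv:math/0612112.

\bibitem{Lu} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and
$K$-theory}, Springer, 2002.

\bibitem{LS} W.~L\"uck and T.~Schick, \emph{$L^2$-torsion of hyperbolic manifolds of finite
volume}, Geom. Funct. Anal. \textbf{9} (1999).

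\bibitem{Ly} R.~A. Lyman, \emph{Train track maps on graphs of groups}, Groups Geom. Dyn.
\textbf{16} (2022).

\bibitem{RA} J.~A. Robinson Arrieta, \emph{Chain flaring fails on the rose for atoroidal
irreducible automorphisms}, arXiv:2610.34571.

\bibitem{Sch} W.~M. Schmidt, \emph{On badly approximable numbers and certain games},
Trans. Amer. Math. Soc. \textbf{123} (1966).

\end{thebibliography}

\end{document}
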